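\documentclass[aps,pre,preprint,amsfonts,amssymb,amsmath]{revtex4}

\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\hg}{\hat g}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eq}[1]{Eq.~(\ref{#1})}
\newcommand{\secref}[1]{Sec.~\ref{#1}}

\begin{document}

\title{Intermittent decay of passive scalar in a finite-scale random flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the decay rates of a passive scalar in a white-in-time random flow whose wave number is $N\gg1$ times that of the periodic box. In $d\ge2$ dimensions, the moment of any order $p>0$ is proved to decay at the rate $p\kappa-N^{-d-2}\mu(p)+o(N^{-d-2})$, uniformly in the molecular diffusivity and the initial condition. Here $\kappa$ is the rate of turbulent diffusion of the box-scale mode and $\mu(p)$ is the principal eigenvalue of an explicit operator on the $2d$ box modes. For $d\ge3$ and a velocity spectrum with an algebraic tail, however weak, almost every realization decays at the rate $\kappa-N^{-d-2}\mu'(0)+o(N^{-d-2})$. The corrections come from random fluctuations of the eddy diffusivity. They make the ``strange mode'' intermittent: its ensemble flatness grows exponentially, at a rate that we obtain in closed form for a narrow-band flow. Single realizations decay more slowly than the mean field in three dimensions, and faster in a two-dimensional narrow-band flow.
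\end{abstract}

\maketitle

\section{Introduction}

A passive scalar stirred by a smooth random flow in a bounded domain eventually decays exponentially, in a pattern known as the strange mode \cite{Pierrehumbert}. Schekochihin, Haynes, and Cowley \cite{SHC} modeled the box by an infrared cutoff in the spectral equation. They found that, when the box is much larger than the eddies, the variance decays at the rate of turbulent diffusion of the largest mode. This global control is supported by further theory and by simulations \cite{HV,TAO,NV}. The theory concerns the mean variance, however. Other moments and single realizations are expected to follow suit because the homogenized equation is deterministic \cite{NV}. Self-similar statistics have been seen numerically \cite{SP}, and departures from them have been studied for random shear flows \cite{Vanneste}. In this paper, we prove the turbulent-diffusion law for all positive moments and, under one further assumption, for single realizations. We also calculate the next term, which is where these rates first differ.

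The mechanism is simple. Eddies $N$ times smaller than the box act on the box-scale gradient and create fluctuations of relative size $1/N$. Advection of these fluctuations produces a random large-scale flux, which is a sum over $\sim N^d$ eddies. The eddy diffusivity thus acquires a white-noise part with variance $\sim N^{-d-2}$ (cf.\ stochastic backscatter \cite{Leith} and fluctuations in homogenization \cite{DGO}). This noise is multiplicative, so it shifts each decay rate by a different amount. The difficulty is that $t\to\infty$ comes before $N\to\infty$. Every rare event then occurs, including those that empty the box modes.

Existing rigorous results do not identify these rates. Convergence to the homogenized equation is known over finite times \cite{Galeati,FGL}, and so are lower bounds on the decay rate that are uniform in the molecular diffusivity \cite{GY,LTZ}. Upper bounds are harder \cite{HPRY}. Uniform ones were obtained by Chemnitz and Chemnitz \cite{CC} for two special box-scale flows, and by Stacy \cite{Stacy} for general two-dimensional flows with finitely many modes. For small eddies, the latter bound exceeds the turbulent-diffusion rate by a factor $\gtrsim N^2$.

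We study the equation
\begin{equation}
\partial_t\theta+{\bf u}\cdot\nabla\theta=\eta\Delta\theta
\label{AD}
\end{equation}
in the periodic box $[0,2\pi)^d$, $d\ge2$, in the Stratonovich sense. The initial field is any nonzero square-integrable function with zero mean. The velocity is Gaussian and white in time \cite{Kraichnan}:
\begin{equation}
\E\,u^i(t,{\bf r})u^j(t',{\bf r}')=\delta(t-t')\sum_{q\in\mathbb{Z}^d}c_qP_q^{ij}e^{iq\cdot({\bf r}-{\bf r}')},
\qquad c_q=z_NN^{-d}g(q/N),
\end{equation}
where $P_q$ projects perpendicularly to $q$. The profile $g\ge0$ is smooth and isotropic, vanishes for $|\xi|\le r_0$ with some $0<r_0\le1$, and satisfies
\begin{equation}
\int g(\xi)P_\xi\,d\xi=I,\qquad g+|\nabla g|\le C\hg,\qquad \hg(\xi)=\jb{\xi}^{-\sigma},
\end{equation}
with $\jb{\xi}=(1+|\xi|^2)^{1/2}$ and some $\sigma\ge d+7$. The factor $z_N=1+O(1/N)$ is fixed by $\sum_qc_qP_q=I$. In the notation of \cite{SHC}, $k_{\rm box}=\kappa_0=1$ and $k_{\rm flow}=N$. We take $0<\eta\le1$ and write
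\begin{equation}
\kappa=\eta+\tfrac12,\qquad \eps=N^{-d-2}.
\end{equation}
The box modes of the mean field $\E\theta$ decay at exactly the rate $\kappa$.

Our two results involve a function $\mu(p)$ that does not depend on $N$ and is defined in \secref{sec_mu}. Let $\|\theta\|$ be the root mean square over the box.

\emph{Result A. For each $p>0$, every limit point $\gamma_p$ of $-t^{-1}\ln\E\|\theta(t)\|^p$ as $t\to\infty$ satisfies}
\begin{equation}
\gamma_p=p\kappa-\eps\mu(p)+o(\eps).
\label{resA}
\end{equation}
\emph{For $p\ge1$, the same holds with $\|\theta\|^p$ replaced by the box average of $|\theta|^p$.}

\emph{Result B. Almost surely, every limit point $\gamma$ of $-t^{-1}\ln\|\theta(t)\|$ satisfies}
\begin{equation}
\gamma\ge\kappa-\eps\mu'(0)+o(\eps).
\label{resB}
\end{equation}
\emph{Equality holds if $d\ge3$ and, for some $c>0$,}
\begin{equation}
g(\xi)\ge c\,\hg(\xi)\quad\text{for all large }|\xi|.
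\label{tail}
\end{equation}
The errors refer to $N\to\infty$ at fixed $d$, $g$, and $p$. Their bounds are deterministic and uniform in $\eta$ and in the initial field.

Section~\ref{sec_small} shows that the small scales are slaved to the box modes. In \secref{sec_main}, we eliminate them, prove both results, and evaluate the rates. Section~\ref{sec_disc} discusses the outcome and its limitations.

\section{Small-scale estimates}
\label{sec_small}

We multiply $\theta$ by $e^{\kappa t}$ and keep the same symbol for the product. In It\^o form, its Fourier coefficients obey
\begin{equation}
d\theta_m=-\kappa(m^2-1)\theta_m\,dt-i\sum_q(m\cdot dW_q)\,\theta_{m-q},
\label{modes}
\end{equation}
where $W_{-q}=W_q^*$ and $dW_q\otimes dW_{q'}^*=\delta_{qq'}c_qP_q\,dt$. The solution is unique, continuous in $L^2$, and square integrable in time with values in $H^1$ \cite{KR}, which justifies the It\^o calculus below. We denote the drift of a functional $F$ by $LF$ and the rate of its quadratic variation by $[F]$. Constants $c,C>0$ may depend on $d$, $g$, $p$, and any parameters shown as subscripts, but not on $N$, $\eta$, or $\theta$. Functions of $\xi$ are evaluated on the lattice at $\xi=m/N$.

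For $Z_v=\sum_mv(m)|\theta_m|^2$ with a bounded even weight $v$, \eq{modes} gives $LZ_v=Z_{\cL v}$, where
\begin{equation}
\cL v=Jv+(2\kappa-2\eta m^2)v,\qquad
Jv(m)=\sum_qc_q|P_qm|^2\{v(m+q)-v(m)\}.
\end{equation}
It also gives
\begin{align}
[Z_v]&=4\sum_qc_q\Big|\sum_mP_qm\,v(m)\theta_m\theta_{q-m}\Big|^2
\label{QVa}\\
&=\sum_qc_q\Big|\sum_mP_qm\,\{v(m)-v(m-q)\}\theta_m\theta_{q-m}\Big|^2,
\label{QVb}
\end{align}
the second form following from the substitution $m\to q-m$.

Let $k,k'$ always denote the $2d$ unit lattice vectors. Let $X$ be the projection of $\theta$ on the real $2d$-dimensional space $V$ of these box modes, and put $x=|X|^2=\sum_k|\theta_k|^2$. Then $X$ is a martingale. Its covariance rate, as a quadratic form in $\phi\in V$, and the trace of that form are
\begin{equation}
\cC_\theta(\phi)=\sum_nc_n\Big|\sum_kP_nk\,\phi_k\theta_{n-k}\Big|^2,\qquad
T=\sum_{m,k}c_{m+k}|P_{m+k}k|^2|\theta_m|^2.
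\label{cov}
\end{equation}
Set $\nu(m)=\min(|m|,N)^2$ and $H=Z_{\nu\hg}$. Since $g$ vanishes near the origin, $T\le C\eps H$.

We measure the rest of the field in a weak norm (cf.\ \cite{CDG,LTZ}). For small positive $s\le1/8$, $\rho$, and $\zeta$, let
\begin{equation}
v=w+\zeta+\rho^{-1}1_B,\qquad w=2\jb{\xi}^{-2s},\qquad B=\{1<|m|\le\rho N\}.
\end{equation}
Write $Z=Z_v$ and $D=Z_{\nu v}$. Then $x\le Z\le D\le N^2Z$ and $H\le D$. The only purpose of $\zeta$ is to make $Z$ equivalent to $\|\theta\|^2$ at fixed $N$ and $\eta$. We claim that
\begin{equation}
LZ\le-c_1sD+Cx,\qquad [Z]\le Cs^2ZD,\qquad T\le C\eps D.
\label{slave}
\end{equation}
Here $c_1$ and $C$ do not depend on $s$ or $\rho$, provided that we choose first $s$, then $\rho$ small, then $N$ large, and finally $\zeta$ small (depending on $\eta$).

The third bound is already proved. For the first, consider the continuum version of $N^{-2}J$,
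\begin{equation}
\cJ W(\xi)=\int g(\xi')|P_{\xi'}\xi|^2\{W(\xi+\xi')-W(\xi)\}\,d\xi'.
\end{equation}
The factor $|P_{\xi'}\xi|^2=|\xi|^2\sin^2\varphi$ turns the angular measure $\sin^{d-2}\varphi\,d\varphi$ into that of $d+2$ dimensions. For radial $W$, therefore, $\cJ W/|\xi|^2$ is an average of spherical means of $W$ in $\mathbb{R}^{d+2}$, over radii at least $r_0$, minus $W$. In that space, $\Delta\jb{\xi}^{-2s}\le-2s(d-2s)\jb{\xi}^{-2s-2}$. Spherical means of a superharmonic function decrease with the radius, so evaluating them at radius $r_0$ gives
\begin{equation}
\cJ\jb{\xi}^{-2s}\le-cs|\xi|^2\jb{\xi}^{-2s-2},\qquad 0<s\le3/4.
\label{barrier}
\end{equation}
To pass to the lattice, symmetrize in $\xi'$. The second difference $w(\xi+\xi')+w(\xi-\xi')-2w(\xi)$ and its $\xi'$-gradient are $O(s\jb{\xi'}^5\jb{\xi}^{-2s-2})$. The error of the Riemann sum is thus $O(1/N)$ times the right-hand side of \eq{barrier}, and $Jw\le-c_0s\nu w$.

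The other terms in $\cL v$ are as follows. First,
\begin{equation}
\cL(\rho^{-1}1_B)\le-\tfrac12\rho^{-1}m^21_B+C\rho^{d+1}\nu\hg,
\end{equation}
because $m^2\ge2$ in $B$, and $\sum_{n\in B}n^2c_{n-m}\le C\rho^{d+2}\nu(m)\hg(m/N)$. The last term is absorbed by $c_0s\nu w$ for small $\rho$. Next, $2\kappa w$ is absorbed by $\rho^{-1}m^2$ in $B$ and by $c_0s\nu w$ for $|m|>\rho N$; on the box modes it produces the term $Cx$. Finally, $\cL\zeta+c_1s\nu\zeta$ is negative except at finitely many $m$, where it is absorbed by taking $\zeta$ small. This proves the first bound.

For the second, note that $\zeta$ drops out of \eq{QVb}, and that
\begin{equation}
|m|\,|w(m)-w(m-q)|\le Cs\jb{q/N}^3\{\nu(m)w(m)w(m-q)\}^{1/2}.
\end{equation}
The Cauchy--Schwarz inequality in \eq{QVb} then gives $[Z_w]\le Cs^2ZD$. In \eq{QVa}, it gives $[Z_{1_B/\rho}]\le C\rho^{d+1}ZH$. This completes the proof of \eq{slave}.

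\section{Theory for the box modes}
\label{sec_main}

\subsection{Random eddy diffusivity}
\label{sec_mu}

The spectrum of the fluctuations sustained by a uniform mean gradient is described by the symmetric matrix $S(\xi)$ that solves
\begin{equation}
2\kappa|\xi|^2S(\xi)=\int g(\xi')|P_{\xi'}\xi|^2S(\xi+\xi')\,d\xi'+g(\xi)P_\xi.
\label{Seq}
\end{equation}
We define $S$ by iterating this equation from $S=0$. The iterates increase. Since $2\kappa\ge1$, they are bounded by any $W\ge0$ for which $-\cJ W$ dominates the source. By \eq{barrier} with $s=3/4$, they converge, and
\begin{equation}
\frac{gP_\xi}{2\kappa|\xi|^2}\le S\le C\jb{\xi}^{-3/2}I.
\label{Sbound}
\end{equation}
The integral in \eq{Seq} is a convolution with $gP$, so $S$ is locally Lipschitz away from the origin, uniformly in $\eta$.

By isotropy, there are numbers $a$ and $b$ such that, for all vectors $e,e'$,
\begin{equation}
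\Gamma(e,e')\equiv\int g\,(e\cdot Se)(e'\cdot P_\xi e')\,d\xi=a|e|^2|e'|^2+2b(e\cdot e')^2.
\label{Gamma}
\end{equation}
By \eq{Sbound}, both $a$ and $\omega\equiv a+2b$ lie between two positive constants. With an overbar for the box average, define
\begin{equation}
\cC^0_X(\phi)=\overline{\Gamma(\nabla\phi,\nabla X)},\qquad
\cA f(X)=\tfrac12\tr\big(\cC^0_X\,\nabla_V^2f\big).
\end{equation}
The operator $\cA$ generates the motion of the box modes under a white-noise diffusivity with covariance $\Gamma$.

We have $\cC^0_X(\phi)\ge c|X|^2|\phi|^2$. Acting on functions homogeneous of degree $p$, $\cA$ is therefore an elliptic operator on the unit sphere of $V$. Such an operator has a simple principal eigenvalue with a smooth positive eigenfunction:
\begin{equation}
\cA f=\mu(p)f.
\end{equation}
This defines $\mu(p)$, which is the moment Lyapunov exponent of $\cA$ \cite{Arnold}. It is analytic in $(p,a,b)$, and $\mu(0)=0$. By compactness, we may normalize $f$ so that $f\ge c|X|^p$ and $|\nabla_V^jf|\le C|X|^{p-j}$ for $j\le4$, uniformly in $\eta$.

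\subsection{Elimination of the small scales}

We use the method of perturbed test functions \cite{PSV} to replace $\cC_\theta$ by $\eps\cC^0_X$. Let $0\le\chi\le1$ be a smooth radial cutoff, equal to $1$ for $\rho/4\le|\xi|\le1/\rho$ and supported in $\rho/8\le|\xi|\le2/\rho$, with $|\nabla\chi|\le C\rho$ for $|\xi|\ge1$. Define a quadratic form on $V$ by
\begin{equation}
U(\phi)=\eps\sum_{k,k'}\phi_k\phi_{k'}^*\sum_nh_{kk'}(n/N)\,\theta_{n-k}\theta_{n-k'}^*,\qquad h_{kk'}=\chi\,k\cdot Sk'.
\end{equation}
Since $\chi$ has bounded support, \eq{modes} and the Cauchy--Schwarz inequality give
\begin{equation}
|U|\le C_\rho\eps Z,\qquad [U]\le C_\rho\eps^2N^2Z^2.
\label{Ubound}
\end{equation}
We shall show that
\begin{equation}
\big|LU+\cC_\theta-\eps\cC^0_X\big|\le(C\rho^{1/4}+C_\rho/N)\,\eps D.
\label{corrector}
\end{equation}

Equation~(\ref{modes}) implies
\begin{equation}
L(\theta_m\theta_{m'}^*)=-\kappa(m^2+m'^2-2)\theta_m\theta_{m'}^*+\sum_qc_q(m\cdot P_qm')\theta_{m-q}\theta_{m'-q}^*.
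\end{equation}
Put $m=n-k$, $m'=n-k'$, $\xi=n/N$, and $h=h_{kk'}$. Shift $n$ by $q$ in the last term and replace the sum over $q$ by an integral. The coefficient of $\eps\phi_k\phi_{k'}^*\theta_m\theta_{m'}^*$ in $LU+\cC_\theta$ is then
\begin{equation}
m\cdot M(\xi)m'+N^2g(\xi)\,k\cdot P_\xi k'+O_\rho\big(|m||m'|\hg(\xi)/N\big),
\label{coef}
\end{equation}
where
\begin{equation}
M(\xi)=\int g(\xi')P_{\xi'}h(\xi+\xi')\,d\xi'-2\kappa h(\xi)I.
\end{equation}
The remainder contributes at most $C_\rho\eps D/N$. We also have $|M|\le C$ and $|M|\le C_\rho\hg$.

Consider first $|n|\le\rho N-1$, where $g(\xi)=0$. If $m$ and $m'$ are both box modes, then $M(\xi)=\int gP\,(k\cdot Sk')\,d\xi'+O(\rho+1/N)$. By Parseval's identity and \eq{Gamma}, the main parts of these terms sum to $\eps\cC_X^0$. In all other nonzero terms, $m$ or $m'$ lies in $B$. Since $\sum_{m\in B}m^2|\theta_m|^2\le\rho D$, those terms contribute at most $C\rho^{1/2}\eps D$.

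For $|n|>\rho N-1$, we may replace $m\cdot Mm'$ by $N^2\xi\cdot M\xi$ without changing the form of the remainder in \eq{coef}. By \eq{Seq},
\begin{align}
\xi\cdot M\xi+g\,k\cdot P_\xi k'
&=\int g(\xi')|P_{\xi'}\xi|^2\{\chi(\xi+\xi')-\chi(\xi)\}\,k\cdot S(\xi+\xi')k'\,d\xi'\nonumber\\
&\quad+\{1-\chi(\xi)\}\,g\,k\cdot P_\xi k'.
\end{align}
The region $|\xi+\xi'|\le\rho/4$ contributes $O(\rho^d|\xi|^2\hg)$. Elsewhere, the difference of cutoffs is $O(\rho|\xi'|)$, which by \eq{Sbound} gives $O(\rho|\xi|^2\jb{\xi}^{-3/2})$. We use this for $|\xi|\le4/\rho$. For larger $\xi$, only $|\xi'|\ge|\xi|/2$ contributes, giving $O(|\xi|^{2+d-\sigma})$. The last term vanishes unless $|\xi|\ge1/\rho$. Each of these contributions is at most
\begin{equation}
C\rho^{1/4}\min(|\xi|,1)^2\jb{\xi}^{-1/4}\le C\rho^{1/4}N^{-2}\nu w.
\end{equation}
Summing over $n$ proves \eq{corrector}.

Now fix any real $p$, and let
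\begin{equation}
\alpha=|p|/2,\qquad y=Z/x,\qquad Y=\eps^{-2/3},
\end{equation}
with $y=\infty$ if $X=0$. In the region $y\le Y$, introduce
\begin{equation}
F_0=f(X)+\tfrac12\tr\big(U\nabla_V^2f\big),\qquad G=y^{2+\alpha}|X|^p.
\end{equation}
By \eq{Ubound}, $F_0=f\{1+O_\rho(\eps y)\}$. It\^o's formula gives
\begin{equation}
LF_0=\tfrac12\tr\big\{(\cC_\theta+LU)\nabla_V^2f\big\}+O\big(|U|T|X|^{p-4}+([U]T)^{1/2}|X|^{p-3}\big).
\end{equation}
Use Eqs.~(\ref{slave}), (\ref{Ubound}), and (\ref{corrector}), together with $N\eps^{1/2}\le1/N$ and $ZD|X|^{p-4}\le GD/Z$. The result is
\begin{equation}
|LF_0-\eps\mu f|\le(C\rho^{1/4}+C_\rho/N)\,\eps\,GD/Z.
\label{LF0}
\end{equation}

The function $G$ absorbs this error. Indeed,
\begin{equation}
\frac{LG}{G}\le(2+\alpha)\frac{LZ}{Z}+C\frac{[Z]}{Z^2}+C\frac{T}{x}
\le\big(-2c_1s+Cs^2+C\eps^{1/3}\big)\frac DZ+\frac Cy.
\end{equation}
We fix $s$ small; a single value serves for all $|p|\le1$. For large $y$, the term $C/y$ is absorbed because $D\ge Z$. For bounded $y$, we have $G/y\le C_sf$. Hence
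\begin{equation}
LG\le-\tfrac12c_1s\,GD/Z+C_sf.
\label{LG}
\end{equation}
Given $\delta>0$, choose $\rho$ so that $C\rho^{1/4}\le\delta c_1s/8$ in \eq{LF0}, and put
\begin{equation}
F_\pm=F_0\pm\delta\eps G,\qquad \lambda_\pm=\eps\{\mu(p)\pm C_s\delta\}.
\end{equation}
Equations~(\ref{LF0}) and (\ref{LG}) give $\pm(LF_\pm-\lambda_\pm f)\le-\delta\eps c_1sG/4$ for large $N$. Since $f=F_\pm+O_\rho(\eps G)$, it follows that
\begin{equation}
LF_+\le\lambda_+F_+,\qquad LF_-\ge\lambda_-F_-\qquad\text{for }y\le Y.
\label{subsuper}
\end{equation}

\subsection{Case of $p>0$}
\label{sec_pos}

We begin with the lower bound on the moments. Let $y_0=2C/c_1s$, with $C$ from \eq{slave}, and suppose first that $y\le y_0$ initially. Then $F_->0$ at $t=0$. Let $t_Y$ be the first time at which $y=Y$. At that time $F_-<0$, because $\delta\eps Y^2\to\infty$. Before it, $F_-\le C|X|^p$ and $T/x$ is bounded, so $X$ does not vanish and $\sup|X|^p$ is integrable on finite time intervals. Thus $e^{-\lambda_-t}F_-$, stopped at $t_Y$, is a submartingale, and
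\begin{equation}
C\,\E|X(t)|^p\ge F_-(0)\,e^{\lambda_-t}.
\label{lower}
\end{equation}

Any other initial field reaches $y\le y_0$ with positive probability. To see this, note that positivity of $\E|\theta_m|^2$ passes from $m$ to $m+q$ whenever $c_q>0$ and $q$ is not parallel to $m$ (cf.\ \cite{Stacy}). Two steps, $q$ and $k-q$, lead from $m$ to any nonzero $m+k$. They are both allowed if $q$ lies in a ball of radius $\sim N$ on which $c_q,c_{k-q}>0$ and avoids two lines, which is possible for large $N$. Therefore $\E x$ becomes positive. It never decreases, as $X$ is a martingale. If $y>y_0$ held at all times, \eq{slave} would give $\E Z\to0$, a contradiction. By continuity and the Markov property, \eq{lower} then holds at large times for every initial field, with some positive prefactor.

For the upper bound, $F_+$ must be continued beyond $y=Y$. The following argument works for either sign of $p$. Suppose that $\Phi$ is a smooth positive function of finitely many forms $Z_v$, defined for $\theta\ne0$, such that for large $N$:
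\begin{enumerate}
\item[(i)] $C_\Phi^{-1}\le\Phi/(y^\alpha|X|^p)\le C_\Phi$ for $y\le Y$;
\item[(ii)] $L\Phi\le-c_\Phi\Phi$ for $y\ge Y^{1/2}$;
\item[(iii)] $\Phi/\|\theta\|^p$ has a positive lower bound at fixed $N$ and $\eta$.
\end{enumerate}
Here $c_\Phi,C_\Phi>0$ are independent of $N$ and $\eta$. Put $\tilde\Phi=\delta\eps Y^2\Phi/8C_\Phi$. For large $N$, we have $\tilde\Phi<F_+$ when $Y/2\le y\le Y$, and $\tilde\Phi>F_+$ when $y\le Y^{1/2}$. Define $\Psi=\min(F_+,\tilde\Phi)$ for $y\le Y$ and $\Psi=\tilde\Phi$ for $y\ge Y/2$.

Locally, $\Psi$ is either a function obeying $LF\le\lambda_+F$ or the minimum of two such functions. By the It\^o--Tanaka formula, $e^{-\lambda_+t}\Psi$ is a positive local supermartingale until $\theta$ vanishes. For $p>0$, vanishing of $\theta$ only lowers the moment. For $p<0$, it cannot occur, because $\Psi$ would diverge. By (iii), and since $x\ge Z/Y$ for $y\le Y$,
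\begin{equation}
\E\|\theta(t)\|^p\le{\rm const}\times e^{\lambda_+t},
\label{upper}
\end{equation}
where the prefactor may depend on $N$, $\eta$, and the initial field.

For $p>0$, take $\Phi=Z^{p/2}$. Conditions (i) and (iii) are immediate, and (ii) follows from \eq{slave} for small $s$. As $\delta$ is arbitrary, Eqs.~(\ref{lower}) and (\ref{upper}) prove \eq{resA}.

The norm does not matter. On one side, $|X|\le C\|\theta\|_{L^1}$. On the other, Nash's argument \cite{Nash} gives $\|\theta(t+1)\|_{L^\infty}\le C_\eta\|\theta(t)\|$. It uses only the energy identities for the $L^r$ norms, to which incompressible advection does not contribute. This completes the proof of Result A.

\subsection{Case of $p<0$ and single realizations}

The norm of the solution of \eq{AD} is nonincreasing. Markov's inequality and the Borel--Cantelli lemma at integer times therefore turn \eq{upper} into the almost-sure bounds
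\begin{equation}
\gamma\ge\kappa-\lambda_+/p\quad(p>0),\qquad \gamma\le\kappa-\lambda_+/p\quad(p<0).
\end{equation}
We have $\mu(p)/p=\mu'(0)+O(p)$. Choosing first $|p|$ small and then $\delta\ll|p|$, we obtain \eq{resB}. Equality will follow if we can construct $\Phi$ for all negative $p$ in a fixed neighborhood of zero. For this we assume $d\ge3$ and \eq{tail}.

The task is to prevent $X$ from lingering near zero. The logarithm of the length of a vector martingale has nonnegative drift if no eigenvalue of its covariance exceeds half the trace. This is the idea of \cite{CC}, developed further in \cite{Stacy}. Here the condition holds only approximately. Dropping $P_n$ in \eq{cov} and using $|\nabla g|\le C\hg$, we find
\begin{align}
\cC_\theta(\phi)&\le\sum_{m,k}|\phi_k|^2(c_{m+k}+c_{m-k})|\theta_m|^2
\le|\phi|^2\Big(2\sum_mc_m|\theta_m|^2+C\eps H/N\Big),\nonumber\\
T&=2(d-1)\sum_mc_m|\theta_m|^2+O(\eps H/N).
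\end{align}
Hence, for $d\ge3$,
\begin{equation}
\|\cC_\theta\|\le T/2+C\eps H/N.
\label{planar}
\end{equation}

To handle the error, we regularize $x$ by a form that tracks $T$. Choose $r_1\ge1$ so that \eq{tail} holds for $|\xi|\ge r_1-1$. Let $0\le\psi\le1$ be smooth and radial, with $\psi=0$ for $|\xi|\le r_1$ and $\psi=1$ for $|\xi|\ge r_1+1$. Put
\begin{equation}
v_1=(\zeta_0+\psi)\,\frac{\Lambda\hg}{\Lambda+\eta|\xi|^2},\qquad Z_1=Z_{v_1},\qquad D_1=Z_{\nu v_1}.
\end{equation}
We claim that, for a small $\zeta_0$ and a large $\Lambda$, both independent of $N$ and $\eta$,
\begin{equation}
LZ_1-2[Z_1]/Z_1\ge-C_2T/\eps,\qquad LZ_1\le-T/\eps+C_2D_1.
\label{Z1}
\end{equation}

First, $|Jv_1|\le C\nu\hg$ uniformly in $\zeta_0\le1$ and $\Lambda\ge1$. This is clear for $|\xi|\le1$. For larger $\xi$, use second differences when $|q|\le|m|/2$. When $|q|>|m|/2$, use $c_q\le CN^{-d}\hg(m/N)$ and $|P_qm|\le|m+q|$ in the term $v_1(m+q)$, and $\sum_{|q|>|m|/2}c_q\le C|\xi|^{-2}$ in the term $v_1(m)$.

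Where $\eta|\xi|^2\ge\Lambda\ge(r_1+1)^2$, molecular diffusion gives $\cL v_1\le(C-\Lambda)\nu\hg$. Elsewhere, $\cL v_1\le C\nu\hg$ and $\hg\le2v_1/\zeta_0$. Since $T\le C\eps H$, the second inequality in \eq{Z1} follows for large $\Lambda$.

For the first inequality, pair $m$ with $q-m$ in \eq{QVb} and apply the Cauchy--Schwarz inequality:
\begin{equation}
\frac{[Z_1]}{Z_1}\le4\sum_m|\theta_m|^2\sum_{q:\,|m-q|<|m|}c_q|P_qm|^2\,\frac{\{v_1(m)-v_1(m-q)\}^2}{v_1(m-q)}.
\end{equation}
For $|\xi|<r_1$, the inner sum is at most $C\zeta_0m^2$. On the other hand, $\cL v_1\ge(c-C\zeta_0)m^2$ there, because the modes $2r_1+1\le|q|/N\le2r_1+2$ connect $m$ to the region where $\psi=1$. These $m$ thus contribute positively if $\zeta_0$ is small.

For $|\xi|\ge r_1$, we have $\cL v_1\ge-C_\Lambda N^2\hg$, and the inner sum is at most $C_{\zeta_0}N^2\hg$. The latter follows from the same splitting at $|q|=|m|/2$, with $|\nabla v_1|\le C_{\zeta_0}v_1/\jb{\xi}$ and $v_1(m)\le C_{\zeta_0}v_1(m-q)$. Finally, Eqs.~(\ref{tail}) and (\ref{cov}) show that the part of $H$ from $|\xi|\ge r_1$ is at most $CT/\eps$. This proves \eq{Z1}. It also shows that $\eps H\le C(T+\eps D_1)$, where we now absorb $\zeta_0$ and $\Lambda$ into the constants.

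For $0<A\le1$ and large $K$, define
\begin{equation}
Q_1=x+\eps Z_1/K,\qquad Q_2=x+2\eps Z_1,\qquad Q=Q_1^{1+A}Q_2^{-A}.
\end{equation}
Let $\pi_j=1-x/Q_j$ and $\tau=T/(\eps Z_1)$. Then $T/Q_1=K\tau\pi_1$ and $T/Q_2=\tau\pi_2/2$. Also, $Lx=T$ and $[x]\le4x\|\cC_\theta\|$. The inequality $(e+e')^2\le e^2/(1-\pi_1/2)+2e'^2/\pi_1$ for real $e,e'$ gives
\begin{equation}
[\ln Q_1]\le4(1-\pi_1/2)\|\cC_\theta\|/Q_1+2\pi_1[Z_1]/Z_1^2.
\end{equation}
Inserting Eqs.~(\ref{planar}) and (\ref{Z1}) into $L\ln Q_j=T/Q_j+\pi_jLZ_1/Z_1-[\ln Q_j]/2$, we obtain, for $N\ge CK$ and $C_3=C_2+3$,
\begin{align}
L\ln Q_1-K^{-1}[\ln Q_1]&\ge\tau\big(K\pi_1^2/2-C_3\pi_1\big)-(CK/N)D_1/Z_1,
\label{Q1}\\
-L\ln Q_2-\tfrac12[\ln Q_2]&\ge\tau\pi_2/2-C_2D_1/Z_1.
\label{Q2}
\end{align}

Add $1+A$ times \eq{Q1} to $A$ times \eq{Q2}. The bracket in \eq{Q1} is negative only if $\pi_1<2C_3/K$. In that case,
\begin{equation}
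\pi_1/\pi_2\le\pi_1+1/2K\le(2C_3+1)/K.
\end{equation}
The total coefficient of $\tau$ is therefore nonnegative if $K\ge4C_3(2C_3+1)/A$. Since $[\ln Q]\le4(1+A)[\ln Q_1]+2A[\ln Q_2]$, we conclude that, for large $N$,
\begin{equation}
L\ln Q-[\ln Q]/4K\ge-2AC_2\,D_1/Z_1.
\label{Q}
\end{equation}

Let $Z_*$ and $D_*$ be $Z$ and $D$ with $\rho$ frozen at one admissible value, independent of $p$ and $\delta$, and with the same $s$ and $\zeta$. Then $D_1/Z_1\le C_4D_*/Z_*$. Indeed, if the modes $|m|\le N$ carry at least half of $Z_*$, then $Z_*\le{\rm const}\times Z_1$, while $D_1\le D_*$. Otherwise, $D_*/Z_*\ge N^2/2$, while $D_1/Z_1\le N^2$.

Fix $A$ so that $4AC_2C_4\le c_1s/2$, and then fix $K$. For $p=-2\alpha$ with $0<\alpha\le1/8K$, take
\begin{equation}
\Phi=(Z_*/Q^2)^\alpha.
\end{equation}
By Eqs.~(\ref{slave}) and (\ref{Q}),
\begin{equation}
\frac{L\Phi}{\Phi}\le\alpha\frac{LZ_*}{Z_*}-2\alpha\big(L\ln Q-2\alpha[\ln Q]\big)
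\le\alpha\Big(-\frac{c_1s}{2}+\frac{Cx}{Z_*}\Big).
\end{equation}
This gives (ii), because $Z_*$ and $Z$ are comparable uniformly in $N$ and $\eta$. Condition (i) holds because $\eps Z_1\le\eps Yx=o(x)$ for $y\le Y$. Condition (iii) follows from $Q\le Q_1\le2Z_*$. Result B is proved.

\subsection{Explicit rates}

Write $X=\sum_i\sqrt{2x_i}\cos(r_i+\varphi_i)$, so that $x=\sum_ix_i$. Performing the box averages in $\cC_X^0$, we find that under $\cA$ the variable $x_i$ has drift $2ax+4bx_i$. The covariance rate of $x_i$ and $x_j$ is $\delta_{ij}(4axx_i+2\omega x_i^2)+8bx_ix_j$. The principal eigenfunction is unique, so it does not depend on the phases. On functions of the $x_i$ that have degree $p$ in $X$,
\begin{equation}
\cA=bp^2+2ax\sum_i(x_i\partial_i^2+\partial_i)+\omega\sum_ix_i^2\partial_i^2,\qquad\partial_i=\partial/\partial x_i.
\label{Aexp}
\end{equation}

Let $\Pi=\sum_ix_i^2/x^2$, which lies between $1/d$ and $1$. Then
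\begin{equation}
\cA|X|^p=\frac p2\big\{2da+4b+(p-2)\,\omega\,(1+\Pi/2)\big\}|X|^p.
\label{Apow}
\end{equation}
By the maximum principle, $\mu(p)$ lies between the extreme values of this coefficient. In particular,
\begin{equation}
\mu(2)=2da+4b,\qquad \mu(4)-2\mu(2)>4\omega.
\end{equation}
The ensemble flatness $\E\overline{\theta^4}/(\E\overline{\theta^2})^2$ thus grows exponentially, at the rate $\eps\{\mu(4)-2\mu(2)\}+o(\eps)$, for every profile $g$.

For $d=3$ and $p=4$, \eq{Aexp} acts on the pair $x^2$, $x^2\Pi$ as a $2\times2$ matrix. Its larger eigenvalue has a positive eigenvector and equals
\begin{equation}
\mu(4)=16b+8a+\omega+\sqrt{64a^2+\omega^2}.
\end{equation}

First-order perturbation theory in \eq{Apow} gives
\begin{equation}
\mu'(0)=(d-1)a-\omega\,\Pi_0/2,
\label{muprime}
\end{equation}
where $\Pi_0$ is the average of $\Pi$ over the stationary distribution of $X/|X|$ under $\cA$. Note that $\mu(2)/2-\mu'(0)=\omega(1+\Pi_0/2)>0$. A typical realization therefore always decays faster than the ensemble root mean square.

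In three dimensions, $P^{11}\le P^{22}+P^{33}$, so \eq{Gamma} gives $\omega\le2a$. Hence $\mu'(0)\ge a>0$. Under \eq{tail} and for large $N$, almost every realization decays \emph{more slowly} than the mean field.

In two dimensions, put $z=x_1/x$ and $\beta=\omega/a$. At $p=0$, \eq{Aexp} becomes $2a\{1+\beta z(1-z)\}\,\partial_zz(1-z)\partial_z$. The stationary density is proportional to $1/\{1+\beta z(1-z)\}$, and \eq{muprime} reads
\begin{equation}
\frac{\mu'(0)}{a}=\Big\{\int_0^1\frac{dz}{1+\beta z(1-z)}\Big\}^{-1}-\frac\beta2.
\label{mu2D}
\end{equation}

Finally, consider a narrow-band flow, the analog of the single-scale flow of \cite{SHC}. Let $g=O(1/\Delta)$ be supported in a shell of width $\Delta\ll1$ about $|\xi|=1$. The difference between $S$ and its lower bound in \eq{Sbound} solves \eq{Seq} with a new source, which is at most $C|\xi|^2(g*g)$ and vanishes for $|\xi|>3$. Two such shells with centers $|\xi|$ apart overlap in a volume $O(\Delta^{3/2}/|\xi|)$, so $g*g\le C\Delta^{-1/2}/|\xi|$. The function $1/|\xi|$ is superharmonic in $\mathbb{R}^{d+2}$, and $-\cJ|\xi|^{-1}\ge c|\xi|$ for $|\xi|\le3$. The difference is therefore $O(\Delta^{-1/2}/|\xi|)$. Up to relative errors $O(\Delta^{1/2})$, angular averaging in \eq{Gamma} gives
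\begin{equation}
a=(d^2-3)\,b,\qquad b=\frac{1}{2\kappa\,d(d+2)}\int g^2\,d\xi.
\end{equation}

Let $n=(\sum_qc_q)^2/\sum_qc_q^2$ be the effective number of velocity wave vectors. In three dimensions, $a=6b$ and $\eps b\simeq3/(40\kappa nN^2)$. Taking $N\to\infty$ and then $\Delta\to0$, we obtain
\begin{equation}
2\kappa-\gamma_2\simeq\frac{3}{\kappa nN^2},\qquad
2\gamma_2-\gamma_4\simeq\frac{3(\sqrt{37}-1)}{5\kappa nN^2}.
\label{narrow}
\end{equation}
In two dimensions, $\beta\to3$. Jensen's inequality shows that \eq{mu2D} is then strictly negative; its value is about $-0.038$. By \eq{resB}, almost every realization of a sufficiently narrow-band planar flow with large $N$ decays \emph{faster} than the mean field. For the four-mode planar flow of \cite{CC}, the mean-field rate is an upper bound on $\gamma$. That bound therefore does not extend to general white-in-time flows.

\section{Discussion}
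\label{sec_disc}

The picture of \cite{SHC}, in which the box mode slowly feeds the flow scale and the flow scale feeds the cascade, is correct to leading order. The return coupling is weak, but it accumulates. In the cutoff model of \cite{SHC}, it appears as a term $\propto\ln t$ in the amplitude of the box mode. In a periodic box, it shifts the decay rate. For the variance, this shift could also be sought from the closed covariance equation used in \cite{HV}. The other moments and the single-realization rate require the random dynamics of the box modes, described by $\cA$.

The resulting intermittency is a difference between realizations, and it develops over a time $\sim1/\eps$. That is about $N^{d+2}$ box-diffusion times, which is consistent with its being negligible in simulations of moderate length. It is compatible with stationary normalized moments within one realization \cite{SP,NV}.

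The results have definite limits. Equality in \eq{resB} is proved only for $d\ge3$ and for spectra with an algebraic tail, which may be arbitrarily weak and steep but is fixed as $N\to\infty$. As in \cite{HPRY}, the tail returns variance directly from high wave numbers to low ones. For compactly supported spectra, or in two dimensions, we have proved Result A and the inequality (\ref{resB}), but not the reverse inequality. The order $p$ is fixed, so moments of order growing with $N$ are not covered. We have also not estimated how large $N$ must be for the correction terms to be accurate. The white-noise assumption is used throughout, and the corresponding calculation for a flow with finite correlation time remains to be done.

\end{document}
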